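\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\FPA}{\textsc{FirstPrice}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{First-Price Auctions Are Easy for Two Bidders\\ and PPAD-Complete for Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In a \emph{first-price auction}, the highest bidder receives the item and pays her bid. We consider the problem of computing an $\epsilon$-Bayes-Nash equilibrium, with $\epsilon$ given in binary, for independent private values, a finite list of bids and uniform tie-breaking. For asymmetric bidders, a polynomial-time algorithm was known when the number of bidders and the number of bids are both fixed \cite{FGHLP}. We determine the complexity for every fixed number of bidders. With \emph{two} bidders the problem is solvable in polynomial time, and exactly so if there are finitely many values. With \emph{three} or more it is PPAD-complete. The hardness proof adapts the encoding of circuits by trapped cuts that was introduced for Consensus-halving in \cite{FFGZ}.
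\end{abstract}

\section{Introduction}

Imagine two developers making sealed offers for a building, or three advertisers competing for a slot on a web page. Offers come from a fixed price list, the highest offer wins and is paid, and ties are settled by lot. Each participant knows what the item is worth to her, and has only statistical knowledge of what it is worth to the others. How should they bid? Can a stable way of bidding be computed quickly? Does it matter whether there are two of them or three?

These situations are \emph{first-price auctions with independent private values} \cite{Vickrey}, and the stable ways of bidding are their Bayes-Nash equilibria. With finitely many bids an equilibrium always exists \cite{Athey}, so finding one is a total search problem. Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Po\c{c}as \cite{FGHLP} proved it PPAD-complete when the bidders may hold inconsistent, subjective beliefs. They singled out the standard case of a common prior as a major open problem.

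Their reduction also needs many bidders, while their algorithm needs a constant number of bidders \emph{and} of bids. This leaves out the setting of the examples above, in which a few asymmetric bidders face a long list of prices. We settle that setting, and show that the boundary of tractability lies between two and three bidders.

\subsection{Our results}

All results concern independent values, a common prior and uniform tie-breaking.

\begin{itemize}
\item With three bidders, or any larger fixed number, finding an $\epsilon$-equilibrium is PPAD-complete (Theorems \ref{thm:three} and \ref{thm:more}). This holds for priors with finite support, and also for priors with piecewise-constant densities.
\item With two bidders, an $\epsilon$-equilibrium can be found in time polynomial in the size of the auction and in $\log(1/\epsilon)$. For priors with finite support, an exact equilibrium can be found in polynomial time (Theorem \ref{thm:two}).
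\item For every fixed number of bidders there is an FPTAS (Theorem \ref{thm:fptas}). So the exponentially small $\epsilon$ in our hardness result cannot be made inverse-polynomial, unless PPAD has polynomial-time algorithms.
\end{itemize}

The hardness proof starts from the idea with which Filos-Ratsikas, Frederiksen, Goldberg and Zhang \cite{FFGZ} proved that Consensus-halving is PPAD-hard. They represent each node of a circuit with feedback by the position of a cut. Two heavy \emph{border} blocks trap the cut in a window, and a light block inside the window makes it implement a gate. A monotone bidding strategy is also a list of cuts, and we trap them in the same way.

In Consensus-halving, however, every gate has its own agent, who may read any window. Here three bidders must serve all the gates, a cut responds only to the opponents' cuts at neighbouring bids, and the signs of these responses are dictated by the auction. We therefore carry the whole computation in two real numbers that travel along the list of bids. The third bidder lets us negate one of these numbers. With two bidders, a certain sign pattern persists along the whole list, and our algorithm exploits it.

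\subsection{Related work}

The closest hardness result is that of Chen and Peng \cite{CP}. They proved PPAD-completeness for independent common priors, with a growing number of bidders and a non-uniform tie-breaking rule that encodes the circuit. For uniform tie-breaking they gave a PTAS. We use their device of putting almost all probability on the value $0$ and linearizing the winning probabilities; they too confine a jump point between fixed masses.

Hardness is also known for discrete subjective priors \cite{FGHK24} and for correlated priors \cite{FGHK25,CCCPS}, and \cite{FGHK25} gives a PTAS for a fixed number of bidders with affiliated values. For identically distributed values, efficient algorithms appear in \cite{FGHK26}, which also reports the first hardness result for an equilibrium problem with independent values and uniform tie-breaking. We know of no published PPAD-hardness result for a bounded number of bidders with independent values.

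For two bidders with two values each, Escamocher et al.\ \cite{EMS} decide whether a pure equilibrium exists. Working backwards from the highest bid, as our algorithm does, is a familiar method for a continuum of bids \cite{MMRS,WSZ}. With finitely many bids, ties occur and bids may be skipped, so a backward step can have no solution or infinitely many. Dealing with this is the main point of Section \ref{sec:two}. A similar boundary between two and three agents, with nested bisection on the easy side, is known for Consensus-halving with monotone valuations \cite{DFH}.

Our reduction uses several other known tools: averaging over samples \cite{DGP,CDT}, high-precision reductions from two-dimensional fixed points \cite{Mehta,DFS}, the simulation of two stacks by planar piecewise-linear maps \cite{Moore}, and undoing a reversible computation \cite{Bennett}.

\section{Preliminaries}

There are $n$ bidders and an explicit list of bids $0=b_0<\dots<b_m\le1$. Independently of the others, bidder $i$ draws a uniform \emph{quantile} $t\in(0,1]$ and has value $Q_i(t)\in[0,1]$. Here $Q_i$ is the quantile function of her prior, with $Q_i(0)=0$. Priors are finite mixtures of atoms and of uniform distributions on intervals, with rational data.

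A strategy assigns a bid to each quantile. As in \cite{FGHLP,CP}, \emph{overbidding}, that is, bidding above one's value, is not allowed in a solution. Let $x_{i,j}$ be the probability that $i$ bids at most $b_j$, with $x_{i,-1}=0$. A \emph{monotone} strategy is described by these \emph{cuts}: the quantiles in $(x_{i,j-1},x_{i,j}]$ bid $b_j$. For an atomless prior this is a pure strategy, while a cut inside an atom means that this value randomizes.

Uniform tie-breaking amounts to giving each bidder an independent uniform priority in $[0,1]$. So bidder $i$ wins with bid $b_j$ with probability
\begin{equation}\label{eq:H}
H_{i,j}=\int_0^1\prod_{k\ne i}\big((1-u)x_{k,j-1}+u\,x_{k,j}\big)\,du,
\end{equation}
which is nondecreasing in $j$. At value $v$ her utility from this bid is $(v-b_j)H_{i,j}$. The \emph{regret} of a quantile is the utility of its best bid minus the utility of its actual bid. A profile is an \emph{$\epsilon$-equilibrium} if each bidder has expected regret at most $\epsilon$. Bounding the regret of every value instead gives a polynomially equivalent problem \cite{CP}.

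\begin{problem}[$n$-\FPA]\mbox{}

\textbf{Input:} The bids, the priors of $n$ bidders, and a rational $\epsilon\in(0,1]$ in binary.

\textbf{Output:} The cuts of a monotone $\epsilon$-equilibrium without overbidding.
\end{problem}

\begin{lemma}\label{lem:perturb}
(a) If each $Q_i$ changes by at most $\delta$ in $L^1$, and each strategy changes on a set of measure at most $\delta$, then expected regrets change by at most $(2n+2)\delta$.

(b) For priors with finite support, an $\epsilon$-equilibrium without overbidding can be turned in polynomial time into a profile, without overbidding but not necessarily monotone, in which every quantile has regret at most $2n\sqrt\epsilon$.
\end{lemma}

\begin{proof}
(a) Each $H_{i,j}$ changes by at most $(n-1)\delta$. So the utility of each bid at quantile $t$ changes by at most $(n-1)\delta$ plus the change in $Q_i(t)$. This accounts for $2n\delta$. The quantiles whose bid changes account for $2\delta$, as regrets lie in $[0,2]$.

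(b) The quantiles with regret above $\sqrt\epsilon$ have measure at most $\sqrt\epsilon$. Move them to best responses. These need not overbid, since bidding $0$ is at least as good as overbidding. All utilities then change by at most $(n-1)\sqrt\epsilon$.
\end{proof}

We can \emph{spread} each atom $v<1$ uniformly over $[v,v+\delta]$, with $\delta$ so small that $(v,v+\delta]$ contains no bid, and an atom at $1$ over $[1-\delta,1]$. By Lemma \ref{lem:perturb}(a), this reduces the problem to the case of piecewise-constant densities. For that case, membership in the class PPAD \cite{Pap} is proved in \cite[Section 4]{FGHLP}.

We write $[t]_I$ for the point of a closed interval $I$ nearest to $t$, and $t^\pm=\max(\pm t,0)$.

\subsection{Two-dimensional fixed points}

\begin{problem}[\textsc{Brouwer}]\mbox{}

\textbf{Input:} A Boolean circuit computing a colouring $\chi:\{0,\dots,G\}^2\to\{0,1,2\}$, where $G=2^k-1$. On the boundary, $\chi(p)=1$ if $p_1\le0$, $\chi(p)=2$ if $p_2\le0<p_1$, and $\chi(p)=0$ otherwise.

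\textbf{Output:} A unit square whose corners carry all three colours.
\end{problem}

\begin{lemma}[\cite{CD}]\label{lem:brouwer}
\textsc{Brouwer} is PPAD-complete.
\end{lemma}

\section{3-\FPA\ is PPAD-hard}

The reduction passes through two intermediate problems. The first is a circuit with feedback that has only two working registers. The second is a linear model of the trapped cuts of three bidders.

\subsection{From Brouwer to Shear}

A \emph{shear program} has two real registers $A,B$ and two totals $U,V$. It is a sequence of instructions of the following kinds, where $\gamma,c$ are rational and $I\ni0$ is a bounded closed interval with rational endpoints:
\begin{align*}
\text{shears:}&\quad A\gets A-2[\gamma B+c]_I,&& B\gets B-2[\gamma A+c]_I,\\
\text{records:}&\quad U\gets U+\gamma B,&& V\gets V+\gamma A.
\end{align*}
Let $F(w)$ be the final value of $(U,V)$ when the program starts from $(A,B)=w$ and $U=V=0$.

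\begin{problem}[\textsc{Shear}]\mbox{}

\textbf{Input:} A shear program and a positive integer $N$ in binary.

\textbf{Output:} A point $w\in[0,N]^2$ with $\ip{F(w)}{w'-w}\le1$ for all $w'\in[0,N]^2$.
\end{problem}

\begin{lemma}\label{lem:shear}
\textsc{Brouwer} reduces to \textsc{Shear} in polynomial time.
\end{lemma}

\begin{proof}
Extend $\chi$ to $\mathbb Z^2$ by the boundary rule. This creates no trichromatic square outside the grid. Translate the colouring by $(2,2)$ and put $N=G+4$. Now colour $0$ does not occur where some coordinate is at most $2$, and colour $r\in\{1,2\}$ does not occur where coordinate $r$ is at least $N-2$.

\medskip\noindent\emph{\textbf{Derived instructions.}} A bounded continuous piecewise-linear function $f$ is a constant plus one ramp for each sloped piece. Hence $A\gets A+f(B)$ and $B\gets B+f(A)$ are sequences of shears. We obtain $U\gets U+f(A)$ from
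\[
U\gets U-B,\qquad B\gets B+f(A),\qquad U\gets U+B,\qquad B\gets B-f(A),
\]
and $V\gets V+f(B)$ symmetrically. Every shear has an inverse on all of $\mathbb R^2$, which is again a shear.

\medskip\noindent\emph{\textbf{Evaluating the circuit.}} Call $(A,B)$ \emph{good} if both coordinates are at distance at least $1/24$ from $\mathbb Z+\frac12$. For a good point, regard the nearest integers as two stacks of bits, with the most significant bit on top. Their heights $h,h'$ are initially $k+3$, and will never depend on the data.

A function of the top $r\le3$ bits of a stack is a step function of its register, with at most seven jumps, all at half-integers. Replace each jump by a centred ramp of width $1/12$. This gives a function $f$ as above that is correct at good points.

Let $\psi:\{0,1\}^r\to\{0,1\}^{r'}$ be injective, with $r,r'\le3$, and extend $\psi^{-1}$ arbitrarily. Reading strings as integers, execute
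\[
B\gets B+2^{h'}\psi(\text{top $r$ bits of }A),\qquad
A\gets A-2^{h-r}\psi^{-1}(\text{top $r'$ bits of }B).
\]
This pops $r$ bits from the first stack and pushes their image onto the second. The point stays good, because both registers change by integers. The same operation is available in the other direction.

We can therefore move a bit between the stacks, exchange two adjacent bits, and append any function of one or two bits. With polynomially many such operations we evaluate the circuit gate by gate. We leave the two bits that encode the colour of the rounded starting point on top of $A$.

\medskip\noindent\emph{\textbf{The program.}} Assign the vectors $(-1,-1)$, $(1,0)$, $(0,1)$ to the colours $0,1,2$. For each $s=0,\dots,11$ do the following.
\begin{enumerate}
\item Add $s/12$ to both registers and evaluate the circuit.
\item Add the first component of the colour's vector to $U$. Move the colour bits to $B$, and add the second component to $V$. For both additions use functions with range in $[-1,1]$.
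\item Undo all the shears of this round, in reverse order.
\end{enumerate}
The last step restores $(A,B)=w$, whether or not the sample $w+(s/12,s/12)$ is good.

At most two of the twelve samples are not good, one for each coordinate. The good samples round to corners of a single unit square. If $n_r$ of them have colour $r$, then
\[
n_0+n_1+n_2\ge10,\qquad |F_r(w)-(n_r-n_0)|\le2\quad(r=1,2).
\]

Let $w$ be a solution and $r\in\{1,2\}$. If $w_r\le N-1$ then $F_r(w)\le1$, and otherwise $n_r=0$. In both cases $n_r\le n_0+3$. If $w_r\ge1$ then $F_r(w)\ge-1$, and otherwise $n_0=0$. In both cases $n_0\le n_r+3$. If one of the three counts were zero, their sum would thus be at most $9$. So the square is trichromatic.
\end{proof}

\subsection{From Shear to Ladder}

For $q\in\mathbb R^3$ define
\[
K=\begin{pmatrix}0&1&1\\1&0&1\\1&1&0\end{pmatrix},\qquad
C(q)=\begin{pmatrix}0&3q_2+q_3&3q_3+q_2\\3q_1+q_3&0&3q_3+q_1\\3q_1+q_2&3q_2+q_1&0\end{pmatrix}.
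\]
A \emph{ladder} has an odd number $L$ of \emph{layers} $y_1,\dots,y_L\in\mathbb R^3$, and we set $y_0=y_{L+1}=0$. Coordinate $i$ of layer $j$ is restricted to an interval $[-\ell_{i,j},r_{i,j}]\ni0$. Let $Y$ be the product of these intervals. Each odd layer has parameters $q_j\in\mathbb Q^3_{\ge0}$ and $c_j\in\mathbb Q^3$, while $q_j=c_j=0$ for even $j$. Put
\[
\Phi_j(y)=K(y_{j-1}-y_{j+1})+C(q_j)y_j+c_j .
\]

\begin{problem}[\textsc{Ladder}]\mbox{}

\textbf{Input:} A ladder with rational data, and a rational $\eta>0$ in binary.

\textbf{Output:} A point $y\in Y$ with $\ip{\Phi(y)}{y'-y}\le\eta$ for all $y'\in Y$.
\end{problem}

A coordinate is \emph{frozen} if its interval is $\{0\}$. An unfrozen coordinate $i$ of an even layer $j$ will act as a Lagrange multiplier for the equation
\begin{equation}\label{eq:link}
\big(K(y_{j-1}-y_{j+1})\big)_i=0.
\end{equation}
We freeze exactly one coordinate $k$ in each even layer. The two remaining equations say that $y_{j-1}-y_{j+1}$ is a multiple of the vector that has $-1$ in position $k$ and $1$ in the other two positions.

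Layers $1,5,9,\dots$ are \emph{register layers}. Their third coordinate is frozen, so they have the form $(A,B,0)$. A \emph{step} leads from one register layer to the next, through an even layer, a \emph{middle layer} and a second even layer. In the first even layer we freeze coordinate $3$. By \eqref{eq:link}, the middle layer is then
\[
(A-\tau,\;B-\tau,\;\tau)
\]
for some $\tau$. There are three kinds of step.

\begin{center}
\begin{tabular}{|l|l|c|c|}
\hline
Step & Middle layer & Frozen in second even layer & Next register layer\\
\hline
$A$-shift & $\tau\in I$ & coordinate 2 & $(A-2\tau,\,B,\,0)$\\
$B$-shift & $\tau\in I$ & coordinate 1 & $(A,\,B-2\tau,\,0)$\\
Flip & coordinate 1 frozen & coordinate 2 & $(-A,\,B,\,0)$\\
\hline
\end{tabular}
\end{center}

The \emph{free} coordinates are the pair $w\in[0,N]^2$ in layer $1$ and the variable $\tau\in I$ of each shift. They form a vector $u$ in a box $\mathcal U$. By the table, equations \eqref{eq:link} determine all odd layers as a linear function $Pu$ of $u$. For a vector $p$ of odd layers, put $W(p)=(C(q_j)p_j+c_j)_{j\text{ odd}}$.

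The next lemma is an exact-penalty argument, which shows that the ladder enforces \eqref{eq:link}.

\begin{lemma}\label{lem:penalty}
Given a sequence of steps and the parameters $q_j,c_j$, one can choose the remaining intervals and $\eta$ in polynomial time so that the free coordinates $u$ of every solution of \textsc{Ladder} satisfy
\begin{equation}\label{eq:VI}
\ip{W(Pu)}{P(u'-u)}\le\tfrac12\qquad\text{for all }u'\in\mathcal U.
\end{equation}
\end{lemma}

\begin{proof}
Split $y$ into its odd layers $p$ and its unfrozen even coordinates $z$. Let $e(p)$ be the vector of left-hand sides of \eqref{eq:link}.

Each odd layer after the first has exactly two coordinates that are neither free nor frozen, and every $2\times2$ submatrix of $K$ is invertible. So $u$ and $e(p)$ determine $p$ linearly, layer by layer. We can thus compute a number $\kappa$ with
\[
\|p-Pu\|_1\le\kappa\|e(p)\|_1 .
\]
Give the remaining odd coordinates intervals around $0$ that are large enough for $Pu'$ to be allowed for every $u'\in\mathcal U$. Let $D$ bound $\|W(p)\|_\infty$ over all allowed $p$. Give the coordinates of $z$ the interval $[-S,S]$, where $S=\kappa D+1$.

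Since $K$ is symmetric,
\[
\ip{\Phi(y)}{y'-y}=\ip{W(p)}{p'-p}+\ip{e(p)}{z'}-\ip{z}{e(p')}.
\]
For a solution $y$, take $p'=Pu'$ and $z'=S\operatorname{sign}e(p)$. As $e(Pu')=0$, we get
\begin{equation}\label{eq:pen}
\ip{W(p)}{Pu'-p}+S\|e(p)\|_1\le\eta .
\end{equation}
For $u'=u$ the first term is at least $-\kappa D\|e(p)\|_1$. Hence $\|e(p)\|_1\le\eta$, and $\|p-Pu\|_1\le\kappa\eta$.

The first term of \eqref{eq:pen} is quadratic in $p$. Compute an $\ell_1$-Lipschitz constant $\Lambda$ for it on the allowed box, valid for all $u'\in\mathcal U$. Replacing $p$ by $Pu$ in that term shows that the left side of \eqref{eq:VI} is at most $(1+\Lambda\kappa)\eta$. We take $\eta=1/(2+2\Lambda\kappa)$.
\end{proof}

\begin{lemma}\label{lem:ladder}
\textsc{Shear} reduces to \textsc{Ladder} in polynomial time.
\end{lemma}

\begin{proof}
We choose steps and parameters so as to shape the left side of \eqref{eq:VI}, which is a sum over the odd layers. Plain letters refer to $Pu$ and dotted letters to $P(u'-u)$. Parameters that are not mentioned are zero.

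\medskip\noindent\emph{\textbf{Load gadget.}} A register layer with $q=(\beta,\alpha,0)/3$ contributes $\alpha\dot AB+\beta\dot BA$, but this requires $\alpha,\beta\ge0$. For arbitrary signs we use two consecutive flips. The register layer that begins the first flip gets $q=(\beta^+,\alpha^+,0)/3$. The one that begins the second holds $(-A,B,0)$ and gets $q=(\beta^-,\alpha^-,0)/3$. The resulting gadget $\mathrm{Load}(\alpha,\beta)$ leaves the registers unchanged and contributes
\[
\alpha\dot AB+\beta\dot BA .
\]

\noindent\emph{\textbf{Record gadget.}} We represent $U\gets U+\gamma B$ by $\mathrm{Load}(\gamma,0)$, and $V\gets V+\gamma A$ by $\mathrm{Load}(0,\gamma)$.

\medskip\noindent\emph{\textbf{Shear gadget.}} Let $M$ be a large number, to be fixed below. We represent $A\gets A-2[\gamma B+c]_I$ by three parts:
\begin{enumerate}
\item $\mathrm{Load}(M(\gamma-1),-M)$;
\item an $A$-shift with interval $I$, whose middle layer has $q_j=\frac M4(1,1,1)$ and $c_j=(0,0,2Mc)$;
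\item $\mathrm{Load}(-M\gamma,0)$.
\end{enumerate}
On that middle layer $C(q_j)=MK$, and $K(A-\tau,B-\tau,\tau)=(B,A,A+B-2\tau)$. In terms of the registers before the gadget, the three parts therefore contribute
\[
M(\gamma-1)\dot AB-M\dot BA,\qquad
M(\dot AB+\dot BA-2\dot\tau\tau)+2Mc\dot\tau,\qquad
-M\gamma(\dot A-2\dot\tau)B .
\]
Their sum is
\begin{equation}\label{eq:gate}
2M\dot\tau\,(\gamma B+c-\tau).
\end{equation}
For a shear of $B$ we use a $B$-shift and exchange the two arguments of each load.

\medskip\noindent\emph{\textbf{Correctness.}} Concatenate the gadgets and apply Lemma \ref{lem:penalty}. A vector $u\in\mathcal U$ describes a run of the program from $w$ in which each shear uses its variable $\tau$ in place of the prescribed value $\tau^*=[\gamma B+c]_I$ (or $[\gamma A+c]_I$). The registers of all such runs are bounded independently of $M$. So the record gadgets together contribute at most $E$ in absolute value, where $E$ has polynomial bit length and does not depend on $M$.

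Let $u$ satisfy \eqref{eq:VI}, and obtain $u'$ by changing one variable $\tau$ to $\tau^*$. Since $\tau\in I$, we have $(\tau^*-\tau)(\gamma B+c-\tau)\ge(\tau^*-\tau)^2$. The other shear gadgets contribute nothing, so \eqref{eq:gate} gives
\[
2M(\tau^*-\tau)^2\le E+\tfrac12 .
\]
Each instruction is Lipschitz with constant $1+2|\gamma|$, and the product of these constants has polynomial bit length. We can thus choose $M$, of polynomial bit length, so that the totals $(\tilde U,\tilde V)$ of the run described by $u$ are within $1/(4N)$ of $F(w)$ in each coordinate.

Finally, obtain $u'$ by changing only $w$ to $w'$. Then $(\dot A,\dot B)=w'-w$ at the start of every gadget, and \eqref{eq:VI} reads $\ip{(\tilde U,\tilde V)}{w'-w}\le\frac12$. Hence $\ip{F(w)}{w'-w}\le1$.
\end{proof}

\subsection{From Ladder to the auction}

Given an instance of \textsc{Ladder}, let the integer $\Gamma\ge2$ bound $L$, $1/\eta$ and the absolute values of all the data. In this subsection, $O(\cdot)$ hides factors bounded by a fixed polynomial in $\Gamma$. We put $\lambda=\Gamma^{-c_0}$ for a sufficiently large absolute integer constant $c_0$.

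The bids are $b_0=0$ and $b_j=\lambda^{3(L+2-j)}$ for $1\le j\le L+1$. We also write $b_{L+2}=1$, although this is not a bid. Define reference probabilities for the bids by
\[
\pi_{i,j}=\lambda^2+6\lambda q_{i,j}\quad(1\le j\le L+1),\qquad \pi_{i,0}=1-\sum_{j\ge1}\pi_{i,j}=1-O(\lambda),
\]
where $q_{i,j}$ is coordinate $i$ of $q_j$. Let $\bar x_{i,j}$ and $\bar H_{i,j}$ be the corresponding cuts and winning probabilities. For $1\le j\le L$ put
\[
\theta_{i,j}=\Big(1-\frac{\lambda^4c_{i,j}}2\Big)\frac{\bar H_{i,j}}{\bar H_{i,j+1}},\qquad
v_{i,j}=\frac{b_{j+1}-\theta_{i,j}b_j}{1-\theta_{i,j}} .
\]
Thus $v_{i,j}-b_{j+1}=\theta_{i,j}(v_{i,j}-b_j)$. By \eqref{eq:H}, we have $\bar H_{i,j}=1-O(\lambda)$ and $\bar H_{i,j+1}-\bar H_{i,j}\ge\lambda^2(1-O(\lambda))$. Hence $\frac12\le\theta_{i,j}\le1-\lambda^2/2$, and
\begin{equation}\label{eq:range}
b_{j+1}<v_{i,j}\le2\lambda^{-2}b_{j+1}<b_{j+2}/2 .
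\end{equation}

Let $\sigma_j=\lambda^3$ for odd $j$ and $\sigma_j=\lambda^4$ for even $j$, and let $r_{i,0}=\ell_{i,L+1}=0$. The prior of bidder $i\in\{1,2,3\}$ consists of the following atoms.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Atom & Value & Probability\\
\hline
Zero & $0$ & $\pi_{i,0}$\\
Border $j$, for $1\le j\le L+1$ & $b_{j+1}/2$ & $\pi_{i,j}-\sigma_j\ell_{i,j}-\sigma_{j-1}r_{i,j-1}$\\
Gate $j$, for $1\le j\le L$ & $v_{i,j}$ & $\sigma_j(\ell_{i,j}+r_{i,j})$\\
\hline
\end{tabular}
\end{center}

The probabilities sum to $1$, and each border has probability at least $\lambda^2/2$. By \eqref{eq:range}, gate $j$ lies between borders $j$ and $j+1$. All numbers have polynomial bit length.

\begin{lemma}\label{lem:auction}
Consider a profile of this auction, without overbidding, in which every quantile has regret at most $b_1\lambda^6$. Then $y_{i,j}=(x_{i,j}-\bar x_{i,j})/\sigma_j$ is a solution of \textsc{Ladder}.
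\end{lemma}

\begin{proof}
\emph{\textbf{The borders trap the cuts.}} We show by induction on $j=1,\dots,L+1$ that every value $v\ge b_{j+1}/2$ bids at least $b_j$. As there is no overbidding, border $j$ then bids exactly $b_j$.

Each bidder bids $b_{j-1}$ with probability at least $\lambda^2/2$. For $j=1$ this is due to the zero atom, and otherwise to border $j-1$. So with probability at least $\lambda^2/4$, one opponent of $i$ bids $b_{j-1}$ and the other bids $0$. In this event $b_j$ wins surely, while $b_{j-1}$ wins with probability at most $\frac12$. Hence $H_{i,j}-H_{i,j-1}\ge\lambda^2/8$. At value $v$, the bid $b_j$ therefore beats every lower bid by at least
\[
v\lambda^2/8-b_j\ge b_j\Big(\frac1{16\lambda}-1\Big)>b_1\lambda^6 ,
\]
which completes the induction.

By \eqref{eq:range}, gate $j$ uses only $b_j$ and $b_{j+1}$. Adding up probabilities gives
\[
x_{i,j}=\bar x_{i,j}-\sigma_j\ell_{i,j}+\Pr[\,i\text{ has value }v_{i,j}\text{ and bids }b_j\,].
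\]
So $y\in Y$. Moreover, $y_{i,j}=r_{i,j}$ if the gate always bids $b_j$, and $y_{i,j}=-\ell_{i,j}$ if it always bids $b_{j+1}$. The cuts with indices $0$ and $L+1$ are at their reference positions.

\medskip\noindent\emph{\textbf{Linearization.}} Define the smooth function
\[
\phi(s,t)=\log\int_0^1(1-u+ue^s)(1-u+ue^t)\,du
=\frac{s+t}2+\frac{s^2+t^2}8+\frac{st}{12}+\cdots .
\]
It is symmetric, and $2\,\partial_s\phi(s,t)=1+(3s+t)/6+O(s^2+t^2)$ near the origin.

Fix a bidder $i$ with opponents $k,l$, and fix $1\le j\le L$. Put $a_{k,j}=\log(x_{k,j}/x_{k,j-1})$. Dividing both $H_{i,j}$ and $H_{i,j+1}$ by $x_{k,j}x_{l,j}$ in \eqref{eq:H}, we get
\begin{equation}\label{eq:ratio}
\log\frac{H_{i,j}}{H_{i,j+1}}=\phi(-a_{k,j},-a_{l,j})-\phi(a_{k,j+1},a_{l,j+1}).
\end{equation}
The reference value of $a_{k,j}$ is $6\lambda q_{k,j}+O(\lambda^2)$. Its actual value exceeds this by $d_{k,j}-d_{k,j-1}$, where
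\[
d_{k,j}=\log(x_{k,j}/\bar x_{k,j})=\sigma_j\big(y_{k,j}+O(\lambda)\big)=O(\lambda^3).
\]
Let $R_{i,j}=2\log\big(H_{i,j}/(\theta_{i,j}H_{i,j+1})\big)$. Expand \eqref{eq:ratio} to first order at the reference point, and recall that $C(q)_{ik}=3q_k+q_l$. In vector form,
\[
R_j=\big(K-\lambda C(q_j)\big)(d_{j-1}-d_j)-\big(K+\lambda C(q_{j+1})\big)(d_{j+1}-d_j)+\lambda^4c_j+O(\lambda^5).
\]
The two terms $Kd_j$ cancel. If $j$ is odd, then $q_{j+1}=0$ and $d_{j\pm1}=O(\lambda^4)$. If $j$ is even, everything except $K(d_{j-1}-d_{j+1})$ is $O(\lambda^4)$. Therefore
\begin{equation}\label{eq:R}
R_j=\begin{cases}\lambda^4\big(\Phi_j(y)+O(\lambda)\big)&\text{for odd }j,\\ \lambda^3\big(\Phi_j(y)+O(\lambda)\big)&\text{for even }j.\end{cases}
\end{equation}

\noindent\emph{\textbf{The gates.}} For gate $j$ of bidder $i$, the utility of $b_j$ minus that of $b_{j+1}$ equals
\[
(v_{i,j}-b_j)\,H_{i,j+1}\,\Big(\frac{H_{i,j}}{H_{i,j+1}}-\theta_{i,j}\Big).
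\]
The first factor is at least $b_1$ and the second is at least $\frac12$. If $|\Phi_{i,j}(y)|>\sqrt\lambda$, then by \eqref{eq:R} the third factor has the sign of $\Phi_{i,j}(y)$ and absolute value at least $\lambda^5$. The gate then uses only the better of its two bids.

So $\Phi_{i,j}(y)>\sqrt\lambda$ forces $y_{i,j}=r_{i,j}$, and $\Phi_{i,j}(y)<-\sqrt\lambda$ forces $y_{i,j}=-\ell_{i,j}$. Both statements are trivial for a frozen coordinate. Consequently $\ip{\Phi(y)}{y'-y}\le6\Gamma^2\sqrt\lambda\le\eta$ for all $y'\in Y$.
\end{proof}

\begin{theorem}\label{thm:three}
$3$-\FPA\ is PPAD-complete. Hardness holds for priors with finite support, and for priors with piecewise-constant densities.
\end{theorem}

\begin{proof}
Take $\epsilon=(b_1\lambda^6/6)^2$. Lemma \ref{lem:perturb}(b) turns an $\epsilon$-equilibrium into a profile as in Lemma \ref{lem:auction}. Hardness for finite supports now follows from Lemmas \ref{lem:brouwer}, \ref{lem:shear} and \ref{lem:ladder}. Spreading the atoms gives hardness for densities. Membership in PPAD was noted after Lemma \ref{lem:perturb}.
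\end{proof}

The proof does not use monotonicity of the given equilibrium, so accepting non-monotone strategies does not make the problem easier. It also extends to more bidders.

\begin{theorem}\label{thm:more}
For every fixed $n\ge3$, $n$-\FPA\ is PPAD-complete, for the same two classes of priors.
\end{theorem}

\begin{proof}
Add $n-3$ bidders of value $0$, who must bid $0$. For the original bidders this leaves $H_{i,j}$ unchanged for $j\ge1$, and can only decrease $H_{i,0}$. So Lemma \ref{lem:auction} remains valid, and we conclude as before with $\epsilon=(b_1\lambda^6/(2n))^2$.
\end{proof}

\section{2-\FPA\ is solvable in polynomial time}\label{sec:two}

\begin{theorem}\label{thm:two}
$2$-\FPA\ can be solved in time polynomial in the size of the auction and in $\log(1/\epsilon)$. If both priors have finite support, an exact mixed equilibrium can be computed in polynomial time.
\end{theorem}

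We first outline the argument. We assign probability to the bids from the highest downwards, starting from two unknown numbers that describe the utilities of the highest values. Both bidders should run out of probability exactly at bid $0$. When the sum of the two unknowns is fixed, we can maintain a curve of partial solutions along which the bidders' remaining probabilities move in opposite directions. Bisection along this curve makes the two final remainders equal, and bisection on the sum makes them almost vanish.

\subsection{From trajectories to equilibria}

A bid of $1$ never gives positive utility, so we may assume $b_m<1$. We may also assume $m\ge1$. Put $Z=2/(1-b_m)$ and $\delta=1/\lceil10mZ/\epsilon\rceil$.

Let $\tilde Q_i$ interpolate $Q_i$ linearly between the multiples of $\delta$, except that $\tilde Q_i(1)=1$. Extend it by constants outside $[0,1]$. This function is nondecreasing and $(1/\delta)$-Lipschitz, and
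\begin{equation}\label{eq:smooth}
\int_0^1|\tilde Q_i-Q_i|\le\delta,\qquad \tilde Q_i(t-\delta)\le Q_i(t)\quad\text{for }t\in(0,1].
\end{equation}

For $1\le j\le m$, let $\rho_j(v)=(v-b_j)/(v-b_{j-1})$ if $v\ge b_j$, and $\rho_j(v)=0$ otherwise. A value $v>b_j$ is indifferent between winning with probability $h$ at $b_j$ and winning with probability $\rho_j(v)h$ at $b_{j-1}$. We use a strictly increasing version of this rule, defined on all of $\mathbb R^2$:
\[
g_{i,j}(x,h)=(1-\delta)\,\rho_j(\tilde Q_i(x))\,[h]_{[0,Z]}+\delta\big(h+Z(x-3)\big).
\]
Its difference quotients in $h$ lie in $[\delta,1]$. Those in $x$ are at least $\delta$, and at most a number of polynomial bit length. For $x\in[0,1]$ and $h\in[0,Z]$,
\begin{equation}\label{eq:g}
-3\delta Z\le g_{i,j}(x,h)-\rho_j(\tilde Q_i(x))\,h<0 .
\end{equation}

Write $\bar\imath$ for the opponent of $i$. A \emph{trajectory} consists of real numbers $x_{i,j}$ for $-1\le j\le m$ and $h_{i,j}$ for $0\le j\le m$, with $x_{i,m}=1$, such that
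\begin{gather}
x_{i,j-1}\le x_{i,j}\quad\text{and}\quad \tfrac12(x_{\bar\imath,j-1}+x_{\bar\imath,j})\le h_{i,j},\quad\text{with at least one equality}\quad(0\le j\le m),\label{eq:comp}\\
h_{i,j-1}=g_{i,j}(x_{i,j-1},h_{i,j})\quad(1\le j\le m).\label{eq:rec}
\end{gather}
By \eqref{eq:H}, the average in \eqref{eq:comp} is the formula for $H_{i,j}$. Thus $h_{i,j}$ is an upper bound on the winning probability, and it is tight if $i$ uses $b_j$. The numbers $x_{i,-1}$ are the \emph{remainders}. They need not be zero, and may be negative.

\begin{lemma}\label{lem:traj}
(a) If $x_{i,-1}<1$ in a trajectory, then $h_{i,m}<Z$.

(b) If both remainders lie in $[0,\delta]$, then the cuts $x_{i,j}$, $j\ge0$, form a $(3m\delta Z+2\delta)$-equilibrium without overbidding for the quantile functions $\tilde Q_1,\tilde Q_2$.
\end{lemma}

\begin{proof}
(a) Let $k$ be the largest index with $x_{i,k-1}<x_{i,k}$. Then $h_{i,k}\le1$ by \eqref{eq:comp}. For $j>k$ we have $x_{i,j-1}=1$. If also $h_{i,j}\ge0$, then \eqref{eq:g}, \eqref{eq:rec} and the monotonicity of $g_{i,j}$ give
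\[
(1-b_j)\min(h_{i,j},Z)\le(1-b_{j-1})h_{i,j-1}+3\delta Z .
\]
Now $(1-b_j)Z\ge2>1+3m\delta Z$. By induction, $(1-b_j)h_{i,j}\le1+3(j-k)\delta Z$ and $h_{i,j}<Z$ for all $j\ge k$. Both bounds are trivial when $h_{i,j}<0$.

(b) All cuts lie in $[0,1]$, so all $h_{i,j}$ are nonnegative. Put $v_j=\tilde Q_i(x_{i,j-1})$. Starting from (a) and applying \eqref{eq:g} downwards, we obtain
\[
0\le h_{i,j-1}<\rho_j(v_j)h_{i,j}\le h_{i,j}<Z\qquad(1\le j\le m).
\]
In particular $\rho_j(v_j)>0$. So $v_j>b_j$, and there is no overbidding.

Let $T_j(v)=(v-b_j)h_{i,j}$. The difference $T_j-T_{j-1}$ is increasing in $v$, and by \eqref{eq:g} its absolute value at $v_j$ is at most $3\delta Z$. The value $v$ of a quantile in $(x_{i,j-1},x_{i,j}]$ satisfies $v\ge v_l$ for $l\le j$, and $v\le v_l$ for $l>j$. Telescoping gives $T_j(v)\ge T_l(v)-3m\delta Z$ for every $l$.

By \eqref{eq:comp}, a bid $b_l\le v$ has utility at most $T_l(v)$. The bid $b_j$ has utility $T_j(v)$, up to a loss of $\delta/2$ caused by the opponent's remainder when $j=0$. Finally, the quantiles in $(0,x_{i,-1}]$ bid $0$ and add at most $\delta$ to the expected regret.
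\end{proof}

\subsection{A monotone curve of trajectories}

The \emph{state} at level $j$ is $(x_1,x_2,h_1,h_2)=(x_{1,j},x_{2,j},h_{1,j},h_{2,j})$. Primes refer to level $j-1$. Put $w_i=2h_{\bar\imath}-x_i$. Then \eqref{eq:comp} says that, for both bidders,
\begin{equation}\label{eq:step}
x_i'\le\min(x_i,w_i),\qquad\text{and}\qquad x_i'<x_i\ \text{ implies }\ x'_{\bar\imath}=w_{\bar\imath}.
\end{equation}
A continuous curve of states, parametrized by $\mathbb R$, is \emph{ordered with rate $\kappa>0$} if
\begin{itemize}
\item $x_1$ and $w_2$ are nondecreasing, while $x_2$ and $w_1$ are nonincreasing;
\item $x_1-w_1$ and $w_2-x_2$ have all difference quotients at least $\kappa$.
\end{itemize}

Fix a real number $\tau$. At level $m$ take the curve $\gamma_m(t)=(1,1,\tau+t,\tau-t)$, which is ordered with rate $1$. Given an ordered curve $\gamma_j$, let the \emph{root} $t_i$ be the unique parameter at which $x_i=w_i$, and let $\ell=|t_1-t_2|/2$. For $s\in\mathbb R$, evaluate $\gamma_j$ at
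\begin{equation}\label{eq:t}
t=\frac{t_1+t_2}2+\operatorname{sign}(t_1-t_2)\,[s]_{[-\ell,\ell]},
\end{equation}
and define $\gamma_{j-1}(s)$ by
\begin{equation}\label{eq:next}
x_1'=\min(x_1,w_1)-(-s-\ell)^+,\quad x_2'=\min(x_2,w_2)-(s-\ell)^+,\quad h_i'=g_{i,j}(x_i',h_i).
\end{equation}
For $j=0$ only $x_1',x_2'$ are defined. In words, we keep the part of the old curve between the two roots and traverse it from $t_2$ to $t_1$. At each end we attach a ray on which only one bidder uses $b_j$.

\begin{lemma}\label{lem:curve}
For $0\le j\le m$, the curve $\gamma_j$ is ordered with rate $\delta^{m-j}$. Along $\gamma_{-1}$, the first coordinate is nondecreasing and the second is nonincreasing. For every $s$, the states visited in evaluating $\gamma_{-1}(s)$ form a trajectory with $h_{1,m}+h_{2,m}=2\tau$.
\end{lemma}

\begin{proof}
Suppose that $\gamma_j$ is ordered with rate $\kappa\le1$. We check \eqref{eq:step}, and we check that $\gamma_{j-1}$ is ordered with rate $\delta\kappa$. For $j=0$ only the claims about $x'$ are needed. The construction is symmetric under exchanging the bidders and reversing both parameters. So it suffices to treat $x_1'$, $w_1'$ and $x_1'-w_1'$.

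The new curve is continuous, and we consider its pieces separately. Let $\Delta$ denote the increment as $s$ increases within a piece. We have $w_1'=2g_{2,j}(x_2',h_2)-x_1'$ and $2h_2=x_1+w_1$. Changing one argument of $g_{2,j}$ at a time gives
\begin{equation}\label{eq:inc}
\Delta w_1'=2\mu\,\Delta x_2'+\nu(\Delta x_1+\Delta w_1)-\Delta x_1'\qquad\text{for some }\mu\ge\delta,\ \nu\in[\delta,1].
\end{equation}

\noindent\emph{\textbf{Neither bidder uses $b_j$:}} $|s|\le\ell$ and $t_2<t_1$. Between the roots $x_i\le w_i$ for both $i$. So $x'=x$, and \eqref{eq:step} holds. The parameter $t$ increases at unit speed, so $\Delta x_1'\ge0\ge\Delta x_2'$. By \eqref{eq:inc}, $\Delta w_1'\le\nu\Delta w_1\le0$. Hence
\[
\Delta(x_1'-w_1')\ge\Delta x_1-\nu\Delta w_1\ge\delta\kappa\,\Delta s .
\]

\noindent\emph{\textbf{Both bidders use $b_j$:}} $|s|\le\ell$ and $t_1<t_2$. Between the roots $w_i\le x_i$ for both $i$. So $x'=w$, and \eqref{eq:step} holds. Now $t$ decreases at unit speed, so $\Delta x_1'=\Delta w_1\ge0$, $\Delta x_2'=\Delta w_2\le0$ and $\Delta x_1\le0$. By \eqref{eq:inc}, $\Delta w_1'\le\nu\Delta x_1\le0$. Hence
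\[
\Delta(x_1'-w_1')\ge\Delta w_1-\nu\Delta x_1\ge\delta\kappa\,\Delta s .
\]

\noindent\emph{\textbf{Only bidder 2 uses $b_j$:}} $s\ge\ell$. Here $t=t_1$, so $x_1'=x_1=w_1$, and \eqref{eq:step} holds. The old state is constant, $\Delta x_1'=0$ and $\Delta x_2'=-\Delta s$. Hence $\Delta w_1'=-2\mu\Delta s\le-\delta\Delta s$.

\medskip\noindent\emph{\textbf{Only bidder 1 uses $b_j$:}} $s\le-\ell$. Here $t=t_2$, so $x_2'=x_2=w_2$, and \eqref{eq:step} holds. The old state is constant, $\Delta x_1'=\Delta s$ and $\Delta x_2'=0$. Hence $\Delta w_1'=-\Delta s$.

\medskip
The required signs and rate hold in each case, and \eqref{eq:rec} holds by construction.
\end{proof}

\begin{lemma}\label{lem:compute}
In polynomial time one can approximate, to within $\delta/2$, the cuts of a trajectory whose remainders lie in $[0,\delta]$.
\end{lemma}

\begin{proof}
\emph{\textbf{Computing the curves.}} For the moment, regard the roots of all levels as independent inputs to \eqref{eq:t} and \eqref{eq:next}. The right side of \eqref{eq:t} is Lipschitz in $(t_1,t_2,s)$, also across $t_1=t_2$, because $\ell=0$ there. An evaluation of $\gamma_{j-1}$ uses a single evaluation of $\gamma_j$. So each visited state is obtained from $\tau$, $s$ and the roots by composing $O(m)$ explicit maps, each with a Lipschitz constant of polynomial bit length.

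It follows that the states, and the differences $x_i-w_i$, are $\Lambda$-Lipschitz in all these inputs, for some $\Lambda$ of polynomial bit length. By rounding intermediate results, we can evaluate them to any polynomial number of bits in polynomial time.

By Lemma \ref{lem:curve}, each true root is the zero of a monotone function whose slopes are at least $\delta^m$ in absolute value. A uniform change of $e$ in this function moves the zero by at most $\delta^{-m}e$. Induction over the $m+1$ levels gives the following for $\tau\in[-1,Z]$.
\begin{itemize}
\item The magnitudes of the true roots, and their Lipschitz constants as functions of $\tau$, are bounded by numbers of polynomial bit length.
\item If the roots above level $j$ are known to within $e$, bisection finds those of level $j$ to within $3\Lambda\delta^{-m}e$.
\end{itemize}
We compute the roots level by level and store them, so these bisections are not nested. Errors grow by a total factor of at most $(3\Lambda\delta^{-m})^{m+1}$, and polynomial working precision suffices.

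\medskip\noindent\emph{\textbf{Equalizing the remainders.}} Write $\gamma_{-1}(s)=(x_1(s),x_2(s))$. The difference $x_1-x_2$ is nondecreasing, with slope $1$ on both rays. So it has a zero, in a range of polynomial bit length. The common value of the remainders there is
\[
z(\tau)=\max_s\min\{x_1(s),x_2(s)\}.
\]
For every $s$, this number lies between $x_1(s)$ and $x_2(s)$. Bisection on $s$ therefore makes both remainders as close to $z(\tau)$ as we wish. The formula also shows that $z$ has a Lipschitz constant of polynomial bit length.

\medskip\noindent\emph{\textbf{Choosing $\tau$.}} If $\tau=-1$, then some $h_{i,m}\le-1$. By \eqref{eq:comp}, $x_{\bar\imath,m-1}<0$, so $z(-1)<0$. If $\tau=Z$, then some $h_{i,m}\ge Z$, so $z(Z)=1$ by Lemma \ref{lem:traj}(a).

Bisection on $\tau$ thus finds a point with $|z(\tau)-\delta/2|\le\delta/4$. For this $\tau$, find $s$ with $|x_1(s)-x_2(s)|\le\delta/4$. The trajectory determined by $(\tau,s)$ has both remainders in $[0,\delta]$, and we evaluate its cuts.
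\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $x_{i,j}$ be the cuts from Lemma \ref{lem:compute}. Compute rationals in $[x_{i,j}+\delta,\,x_{i,j}+2\delta]$, make them nondecreasing in $j$ by taking running maxima, and cap them at $1$. These are the cuts that we output.

Quantile $t$ now bids no more than quantile $t-\delta$ did before, and bids $0$ if $t\le\delta$. By Lemma \ref{lem:traj}(b) and \eqref{eq:smooth}, there is no overbidding with respect to $Q_i$. Each strategy has changed on a set of measure at most $2m\delta$. By Lemma \ref{lem:perturb}(a), the expected regrets in the original auction are at most
\[
3m\delta Z+2\delta+12m\delta\le10m\delta Z\le\epsilon .
\]

For finite supports we finish with the usual rounding by linear programming. Apply Lemma \ref{lem:perturb}(b), and record which triples of a bidder, a value and a bid have positive probability. Over all profiles that use only these triples, minimize the largest regret of a recorded triple. This is a linear program, because each $H_{i,j}$ is linear in the strategy of the single opponent. Its optimum is at most $4\sqrt\epsilon$. The optimum is also a rational whose bit length is polynomial in the size of the auction, independently of $\epsilon$. For a suitable $\epsilon$ of polynomial bit length it is therefore $0$, and an optimal solution is an exact equilibrium.
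\end{proof}

\section{$n$-\FPA\ has an FPTAS for fixed $n$}

We close by showing that high precision is essential in Theorems \ref{thm:three} and \ref{thm:more}.

\begin{theorem}\label{thm:fptas}
For fixed $n$, $n$-\FPA\ can be solved in time polynomial in the size of the auction and in $1/\epsilon$.
\end{theorem}

\begin{proof}
Let $\delta=1/\lceil(2nm+2n+2)/\epsilon\rceil$. Divide $(0,1]$ into cells of length $\delta$, and on each cell lower $Q_i$ to its value at the left endpoint. This changes $Q_i$ by at most $\delta$ in $L^1$. The new auction has finitely many values, so it has an exact monotone equilibrium without overbidding \cite{FGHK25}. Round its cuts up to multiples of $\delta$. Each cell then uses a bid that part of it used before, and by \eqref{eq:H} its regret is at most $2n\delta$.

Consider monotone profiles without overbidding whose cuts are multiples of $\delta$. Call one \emph{locally stable} if no cell gains more than $2n\delta$ by a deviation that passes over no bid used by its bidder. We have just seen that such a profile exists.

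In a locally stable profile all regrets are at most $2nm\delta$. To see this, split an upward deviation at the used bids that it passes. The gain of each part is nondecreasing in the value. So it is at most the gain of a cell that uses the bid at which that part starts. Downward deviations are symmetric.

A locally stable profile can be found by dynamic programming over $j$. A state lists all bidders' cuts on both sides of $b_j$. For each bidder it also lists her nearest used bids below and above $b_j$, if any, together with all bidders' cuts on both sides of those bids. There are $((m+2)/\delta)^{O(n^2)}$ states. A state determines whether $b_j$ is an overbid, and the gains of all the local deviations to $b_j$. Consistency is checked between consecutive states. By Lemma \ref{lem:perturb}(a), the profile found is an $\epsilon$-equilibrium of the original auction.
\end{proof}

\section{Conclusion and Future Work}

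For independent private values and uniform tie-breaking, the complexity of finding a high-precision equilibrium is now known for every fixed number of bidders. It is polynomial for two and PPAD-complete from three on. The method of \cite{FFGZ}, trapping cuts between heavy blocks and reading them as nodes of a circuit, thus applies even when three agents must share all the gates.

Our hard instances use many bids, spaced geometrically. We do not know whether three bidders remain hard when the bids are equally spaced. It is also natural to ask about the opposite regime, with a fixed list of bids and many bidders. Finally, with three bidders the equilibrium conditions are no longer linear, and we leave open whether computing an exact equilibrium is FIXP-complete.

\end{document}
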